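\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{fact}{Fact}

\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Emp}{\mathcal E}
\newcommand{\Out}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\Rad}{\mathfrak R}
\newcommand{\M}{\mathfrak M}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\tr}{\operatorname{tr}}

\title{The optimal complexity term in uniform robust mean estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

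\begin{document}
\maketitle

\begin{abstract}
We study simultaneous estimation of the means of a class of functions from $N$ heavy-tailed, adversarially corrupted observations. When nothing is known about the distribution, existing guarantees are governed by the expected supremum of the empirical process. We construct an estimator, tuned only by the confidence level and the number of outliers, whose error is governed instead by the best truncation of the class. For a class of rank $r\le N$, Gaussian width $w$ and maximal variance $\sigma^2$, its complexity term is
\[
\sqrt{\frac{w\sigma}{N}}\left(\frac{r}{\log(er\sigma^2/w^2)}\right)^{1/4},
\]
while the previous one can be of order $w\sqrt{r/(N\log r)}$. We prove that the new bound is minimax optimal up to absolute constants, and that the same estimator is optimal when $r>N$. In particular, the Gaussian rate $w/\sqrt N$ is unattainable, and the distance oracle used by Bartl and Mendelson to reach it cannot be removed. We apply the results to mean estimation in an arbitrary norm.
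\end{abstract}

\section{Introduction}
\label{sec:intro}

Suppose that $X_1,\ldots,X_N$ are independent observations from an unknown distribution $P$ on a measurable space $S$, and that the expectations $Pf=\E f(X_1)$ have to be estimated at once for all functions $f$ in a class $\F$. Risk minimization is one instance of this problem. Estimation of a mean vector in a given norm is another, with $\F$ the dual unit ball. The empirical means $P_Nf$ are unreliable in the presence of heavy tails or outliers. Minsker \cite{Minsker} showed that suitably tuned M-estimators, which interpolate between Catoni's estimator \cite{Catoni} and the median of means, satisfy
\begin{equation}
\label{eq:old}
\sup_{f\in\F}|\wh\theta(f)-Pf|\le C\left(\Emp(\F)+\sigma(\F)\sqrt{\frac sN}\right),
\qquad \Emp(\F):=\E\sup_{f\in\F}|P_Nf-Pf|,
\end{equation}
with probability at least $1-2e^{-s}$, where $\sigma^2(\F)$ is the largest variance in the class.\footnote{The supremum in \cite{Minsker} is written without absolute values, which is the same thing when $\F=-\F$. In general the absolute values are needed, as the negatives of the functions in Lemma \ref{lem:code} show when $\eta=1$ and $M\to\infty$.} Oliveira and Resende \cite{OR} obtained \eqref{eq:old} for trimmed means, without knowledge of the variance and with optimal dependence on the moments and on the number of outliers. They asked whether the term $\Emp(\F)$ is necessary. The natural candidate to replace it is $w(\F)/\sqrt N$, where $w(\F)$ is the Gaussian width. This is the optimal rate for Gaussian vectors \cite{DL}, and Bartl and Mendelson \cite{BM} attained it for heavy-tailed classes by a procedure that is given the $L_2(P)$ distances in $\F$ up to a constant factor.

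The present work determines what is possible without such information. We propose an estimator that chooses the amount of trimming from the data, and show that it allows one to replace $\Emp(\F)$ by the complexity of an optimally truncated class. We then compare this complexity with the Gaussian width. In the worst case over classes spanning a space of dimension $r\le N$, the factor lost relative to the Gaussian rate drops from $(r/\log r)^{1/2}$ to $(r/\log r)^{1/4}$. A construction based on Reed--Solomon codes shows that no estimator does better, even by a power of the logarithm, however large the sample is.

\subsection{Notation and organization of the paper.}

The letters $c,C,C_0,\ldots$ stand for positive absolute constants whose values may change between occurrences, and $a\asymp b$ means that $cb\le a\le Cb$. To avoid questions of measurability we take $\F\subset L_1(P)$ to be countable. Set $\bar f=f-Pf$, $\nu_p=\sup_{f\in\F}\|\bar f\|_{L_p(P)}$ and $\sigma(\F)=\nu_2$. If $\F\subset L_2(P)$ and $W$ is the isonormal Gaussian process on $L_2(P)$, the \emph{Gaussian width} and the \emph{rank} of $\F$ are
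\[
w(\F)=\E\sup_{f\in\F}|W(\bar f)|,\qquad r(\F)=\dim\operatorname{span}\{\bar f: f\in\F\},
\]
the span being taken in $L_2(P)$. Clearly $\sigma(\F)\le\sqrt{\pi/2}\,w(\F)$. Expansion in an orthonormal basis and the Cauchy--Schwarz inequality give
\begin{equation}
\label{eq:CS}
w(\F)\le\sigma(\F)\sqrt{r(\F)},\qquad \Emp(\F)\le\sigma(\F)\sqrt{r(\F)/N}.
\end{equation}
We will often use the function
\[
\varphi(x)=\frac{x}{\log(ex)},\qquad x\ge1.
\]
It is nondecreasing, and $\varphi(tx)\le t\varphi(x)$ for $t\ge1$. Finally, $\eps_1,\eps_2,\ldots$ are independent random signs, independent of the data.

Section \ref{sec:construction} describes the estimator. The upper bounds are stated in section \ref{sec:main} and compared with earlier work in section \ref{sec:comparison}. Section \ref{sec:lower} contains the lower bounds, and section \ref{sec:vector} treats random vectors. Proofs are collected in sections \ref{sec:proofs} and \ref{sec:supp}.

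\section{Construction of the estimator.}
\label{sec:construction}

We allow contamination from the start. The statistician observes $Y_1,\ldots,Y_N$, produced by an adversary who sees $X_1,\ldots,X_N$ and replaces at most $\Out\ge0$ of them. The integer $\Out$ and a confidence parameter $s\ge1$ are the only tuning parameters. The construction rests on two informal principles.
\begin{enumerate}[(a)]
\item Trimming more observations reduces the uniform fluctuations and increases the bias. The amount dictated by $s$ and $\Out$ alone is in general too small, and the right amount depends on $P$.
\item The uniform error of an estimator computed from one half of the sample is nearly attained at a single function, which is independent of the other half. Hence the observable discrepancy between the two halves controls this error, up to a one-dimensional term.
\end{enumerate}

Assume that $N=2n$ is even; otherwise discard one observation. Let $Y',Y''$ be the two halves of the observed sample and $X',X''$ the corresponding halves of the clean one. Put
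\[
m_0=\lceil s\rceil+\Out,\qquad \mathcal M=\{2^jm_0:\ j\ge0,\ 2^jm_0\le N/32\},
\]
and assume that $\mathcal M$ is nonempty, as it is under the hypotheses of all theorems below. Given $Z\in S^n$, let $u_{(1)}\le\ldots\le u_{(n)}$ be the ordered values $f(Z_1),\ldots,f(Z_n)$. For $m\in\mathcal M$ and an integer $h$ with $|h|\le3$, define
\[
T_m^h(f;Z)=\frac1{n-8m}\sum_{i=4m+1}^{n-4m}u_{(i+hm)}.
\]
This is the average of what remains after the $(4+h)m$ smallest and the $(4-h)m$ largest values are removed. The shift $h$ will absorb the action of the adversary. Following principle (b), set
\begin{align*}
R_m&=\sup_{f\in\F}\max\left\{T_m^2(f;Y')-T_m^0(f;Y''),\ T_m^0(f;Y'')-T_m^{-2}(f;Y')\right\}\in[0,\infty],\\
I_m(f)&=\left\{z\in\R:\ |z-T_m^0(f;Y')|\le R_m\right\}.
\end{align*}
The estimator $\wh\theta(f)$ is defined as follows. \emph{Start from $T^0_m(f;Y')$ with the largest $m\in\mathcal M$, and project successively onto the intervals $I_m(f)$, $m\in\mathcal M$, in decreasing order of $m$.}

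\subsection{Main results.}
\label{sec:main}

For $\Delta>0$, let $\psi_\Delta(u)=\max(-\Delta,\min(u,\Delta))$ be the derivative of Huber's loss. The complexity, the bias and the variance of the class truncated at level $\Delta$ are measured by
\begin{gather*}
\Rad(\Delta)=\E\sup_{f\in\F}\Big|\frac1N\sum_{i=1}^N\eps_i\psi_\Delta(\bar f(X_i))\Big|,\\
b(\Delta)=\sup_{f\in\F}P\big(|\bar f|-\Delta/2\big)_+,\qquad
v^2(\Delta)=\sup_{f\in\F}P\psi_\Delta^2(\bar f).
\end{gather*}
We combine them into
\[
\B(\Delta)=\Rad(\Delta)+b(\Delta)+v(\Delta)\sqrt{\frac sN}+\Delta\frac{s+\Out}{N}.
\]

\begin{theorem}
\label{th:oracle}
Let $\Delta>0$ satisfy $\B(\Delta)\le\Delta/512$. There is an event of probability at least $1-7e^{-s}$, determined by $X_1,\ldots,X_N$, on which
\[
\sup_{f\in\F}|\wh\theta(f)-Pf|\le C\,\B(\Delta)
\]
for every action of the adversary.
\end{theorem}

The estimator does not depend on $\Delta$, so the bound can be optimized over this parameter. The next theorem does so in terms of more familiar quantities. Let $V\subset L_2(P)$ be a finite-dimensional space of centered functions and $\Pi$ the orthogonal projection onto it. Write
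\[
\F_V=\{\Pi\bar f:\ f\in\F\},\qquad \F_V^\perp=\{\bar f-\Pi\bar f:\ f\in\F\}.
\]
If $\F\not\subset L_2(P)$, only $V=\{0\}$ is allowed. Jensen's inequality gives $w(\F_V)\le w(\F)$.

\begin{theorem}
\label{th:width}
Let $\dim V\le r$, let $L\ge1$ be an integer, and assume that $r/L+s+\Out\le cN$. Then for any $q\in(1,2]$ and $p>1$, with probability at least $1-7e^{-s}$,
\begin{equation}
\label{eq:width}
\sup_{f\in\F}|\wh\theta(f)-Pf|\le C\left[\Emp(\F_V^\perp)+w(\F_V)\sqrt{\frac{\varphi(L)}{N}}
+\nu_q\Big(\frac sN\Big)^{1-\frac1q}+\nu_p\Big(\frac{r/L+\Out}{N}\Big)^{1-\frac1p}\right].
\end{equation}
\end{theorem}

The choice of $V,L,p,q$ belongs to the analysis and may depend on $P$. If $V$ contains the whole centered class, the empirical process disappears from the bound.

\begin{corollary}
\label{cor:rank}
Assume that $r(\F)\le r$ and $s+\Out\le cN$, and write $w=w(\F)$, $\sigma=\sigma(\F)>0$. For any real $0<m\le\min(r,N)$, with probability at least $1-7e^{-s}$,
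\begin{equation}
\label{eq:rank-m}
\sup_{f\in\F}|\wh\theta(f)-Pf|\le\frac{C}{\sqrt N}\left(w\sqrt{\varphi(r/m)}+\sigma\sqrt{m+s+\Out}\right).
\end{equation}
If $N\ge\sqrt r\,w/\sigma$, in particular if $N\ge r$, then with the same probability
\begin{equation}
\label{eq:rank}
\sup_{f\in\F}|\wh\theta(f)-Pf|\le C\left[\sqrt{\frac{w\sigma}{N}}\left(\frac{r}{\log(er\sigma^2/w^2)}\right)^{1/4}+\sigma\sqrt{\frac{s+\Out}{N}}\right].
\end{equation}
\end{corollary}

\begin{remark}
A permutation-invariant estimator is obtained by taking, for each $f$, a median of $\wh\theta(f)$ over all $N!$ orderings of the data. By Markov's inequality, with probability at least $1-14e^{-s}$ the event of Theorem \ref{th:oracle} occurs for more than half of the orderings, and then the median satisfies the same bounds. This version also covers the model of \cite{Minsker}, where outliers are added to the sample: up to order, such data form a corrupted sample of size $N+\Out$ in our sense.
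\end{remark}

\subsection{Discussion and comparison with existing bounds.}
\label{sec:comparison}

With $V=\{0\}$ and $r=0$, inequality \eqref{eq:width} becomes
\[
\sup_{f\in\F}|\wh\theta(f)-Pf|\le C\left[\Emp(\F)+\nu_q\Big(\frac sN\Big)^{1-\frac1q}+\nu_p\Big(\frac{\Out}{N}\Big)^{1-\frac1p}\right].
\]
This is the bound of Oliveira and Resende \cite{OR}, which contains \eqref{eq:old}. So, up to constants, nothing is lost in the range $s+\Out\le cN$; their result also covers contamination levels up to $1/2$, which we do not treat. The bounds for general norms in \cite{LM19,DL} involve the same term $\Emp(\F)$.

The gain can be polynomial. For $N\ge r$, the first term in \eqref{eq:rank} is at most $Cw\,\varphi(r)^{1/4}/\sqrt N$, whereas $\Emp(\F)$ can be of order $w\,\varphi(r)^{1/2}/\sqrt N$. This is not only a matter of analysis. The estimator of \cite{OR} removes $k\asymp s+\Out$ values on each side, and Lemma \ref{lem:fixed} shows that its actual error can be of order $w\sqrt{\varphi(r/k)/N}$. Higher moments bring a further improvement: taking $L=1$ in \eqref{eq:width} gives the Gaussian complexity term $w/\sqrt N$ as soon as $r\le cN$ and $\nu_p(r/N)^{1-1/p}\le w/\sqrt N$.

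Bartl and Mendelson \cite{BM} estimate the means of $u(f)$, $f\in\F$, for a given function $u$, at the Gaussian rate. They assume that $\F$ is symmetric and centered, that the $L_4$ and $L_2$ distances in $\F\cup\{0\}$ are equivalent, and that the latter are known up to a constant factor. Proposition \ref{prop:oracle} shows that the last assumption cannot be dropped. Aden-Ali, Cherapanamjeri, H{\o}gsgaard, Larsen and Zhivotovskiy \cite{ACHLZ} found the minimax risk in $\ell_p^d$ for distributions with identity covariance. There the Gaussian rate can fail for small samples, but it holds once $N$ is of order $\min(p,\log d)$. They also show that projection-based median-of-means estimators can be polynomially suboptimal. The obstruction found below concerns all estimators and does not disappear as $N$ grows. Fu, Xu, Zhang and Tao \cite{FXZT} recently showed that the Gaussian width does not control restricted eigenvalues of heavy-tailed designs either.

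Several ingredients of our arguments are borrowed. The analysis of trimming through truncation comes from \cite{LM21,OR}. In particular, the master theorem of \cite{OR} works with truncated classes for a prescribed amount of trimming; what is new in Theorem \ref{th:oracle} is that the best level is matched without knowledge of $P$. Combining intervals is a form of Lepski's method \cite{Lepski}, and principle (b) is related to the ghost sample argument and to Scheff\'e tests \cite{DevLug}. That the sample covariance becomes well behaved after a few points are deleted is known in robust statistics \cite{DKP}, and we prove the version we need by the barrier method of \cite{BSS,SV}. Our lower bound is in the spirit of the example of Dudley, Kulkarni, Richardson and Zeitouni \cite{DKRZ}, in which uniformly bounded metric entropy does not imply learnability over a family of distributions. Finally, the dependence of the estimator on $s$ is unavoidable even for one function \cite{DLLO}. We make no claim of computational efficiency.

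\section{Optimality of the bounds.}
\label{sec:lower}

Fix $N,s,\Out$, an integer $r$ and positive numbers $w,\sigma$. Let $\M$ be the infimum of all $t$ with the following property: for every countable class $\F$ there is an estimator $\widetilde\theta$ such that
\[
\Pr\Big(\sup_{f\in\F}|\widetilde\theta(f)-Pf|>t\Big)\le7e^{-s}
\]
for every adversary and every $P$ under which $r(\F)\le r$, $w(\F)\le w$ and $\sigma(\F)\le\sigma$. The estimator may depend on $\F$ and on all the parameters.

\begin{theorem}
\label{th:minimax}
Let $r\ge2$, $0<\sigma\le w$, $s\ge4$ and $s+\Out\le cN$. Then
\[
\M\asymp\frac{\Psi+\sigma\sqrt{s+\Out}}{\sqrt N},\qquad
\Psi=\min\left\{\sigma\sqrt r,\ \inf_{1\le m\le\min(r,N)}\left(w\sqrt{\varphi(r/m)}+\sigma\sqrt m\right)\right\},
\]
and this rate is attained by $\wh\theta$, which uses none of $r,w,\sigma$. If $w\le\sigma\sqrt r$ and $N\ge\sqrt r\,w/\sigma$, then
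\[
\Psi\asymp\sqrt{w\sigma}\left(\frac{r}{\log(er\sigma^2/w^2)}\right)^{1/4}.
\]
\end{theorem}

Letting $r\to\infty$, we see that no finite bound in terms of $w$, $\sigma$, $s$, $\Out$ and $N$ alone is possible. The theorem describes the worst case over classes with given parameters, and particular classes may be easier. In the examples behind it, $\F$ consists of multiples of indicators, and every estimator has error at least $\Emp(\F)/8$ with probability $1/2$ under one of the distributions (Lemma \ref{lem:code}). Thus the question of \cite{OR} has a two-sided answer. The term $\Emp(\F)$ is necessary for some classes on which it is far larger than the Gaussian rate, while in general it can be improved to the extent described by Theorem \ref{th:minimax}.

The obstruction survives under norm equivalence.

\begin{proposition}
\label{prop:oracle}
For every $N$ there exist a finite class $\F=-\F$ of functions bounded by $2$ and a finite set of distributions with the following properties. Under each of them, all functions in $\F$ are centered, $w(\F)\le2$, and
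\[
\|f-h\|_{L_4}\le6\|f-h\|_{L_2}\quad\text{for all }f,h\in\F\cup\{0\}.
\]
For any estimator $\widetilde\theta$ based on $N$ uncorrupted observations, under one of these distributions $\sup_{f\in\F}|\widetilde\theta(f)-Pf^2|\ge1/4$ with probability at least $1/2$.
\end{proposition}

Given the distance oracle, the main theorem of \cite{BM} with $u(t)=t^2$ yields an error of order $N^{-1/2}$ in this situation.

\subsection{Estimators of the mean of a random vector.}
\label{sec:vector}

Let $X_1\in\R^d$ have mean $\mu$ and covariance matrix $\Sigma\ne0$, and let $\|\cdot\|$ be any norm. Take for $\F$ the linear functionals $\langle u,\cdot\rangle$, where $u$ runs over a countable dense subset $B$ of the dual unit ball. Then
\[
w(\F)=\E\|G\|\ \text{ with }G\sim N(0,\Sigma),\qquad \sigma^2(\F)=\sup_{u\in B}u^T\Sigma u,\qquad r(\F)=\operatorname{rank}\Sigma.
\]
As in \cite{Minsker,LM19}, let $\wh\mu$ minimize $y\mapsto\sup_{u\in B}|\langle u,y\rangle-\wh\theta(u)|$.

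\begin{corollary}
\label{cor:vector}
Let $r=\operatorname{rank}\Sigma\le N$, $w=\E\|G\|$, $\sigma=\sigma(\F)$ and $s+\Out\le cN$. With probability at least $1-7e^{-s}$,
\[
\|\wh\mu-\mu\|\le C\left[\sqrt{\frac{w\sigma}{N}}\left(\frac{r}{\log(er\sigma^2/w^2)}\right)^{1/4}+\sigma\sqrt{\frac{s+\Out}{N}}\right].
\]
\end{corollary}
\begin{proof}
By the triangle inequality and the definition of $\wh\mu$, we have $\|\wh\mu-\mu\|\le2\sup_{u\in B}|\langle u,\mu\rangle-\wh\theta(u)|$. It remains to apply \eqref{eq:rank}.
\end{proof}

The examples used for Theorem \ref{th:minimax} can be realized by norms on $\R^d$ whenever $d\ge3r^2$ (section \ref{sec:proof-ambient}). Hence the corollary is optimal in terms of $r,w,\sigma$. In terms of the ambient dimension we have the following lower bound.

\begin{proposition}
\label{prop:ambient}
For every $d\ge C$ there is a norm on $\R^d$ with the following property. For any $N\ge d^{1/3}$ and any estimator $\widetilde\mu$ based on $N$ uncorrupted observations, there is a finitely supported distribution with $\Sigma\ne0$ under which
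\[
\Pr\left(\|\widetilde\mu-\mu\|\ge c\,\frac{d^{1/6}}{\log d}\,\frac{\E\|G\|}{\sqrt N}\right)\ge\frac12.
\]
\end{proposition}

Thus, for $N\ge d$, the worst-case loss relative to the Gaussian rate lies between $d^{1/6}/\log d$ and $(d/\log d)^{1/4}$, up to constants. In contrast with the dependence on the rank, we do not know the exact exponent here.

\section{Proofs.}
\label{sec:proofs}

We first recall the standard tools. The following is a consequence of Bousquet's version of Talagrand's inequality; see \cite[Chapter 12]{BLM}.

\begin{fact}
\label{fact:conc}
Let $\mathcal G$ be a countable class such that $|g-Pg|\le K$ and $P(g-Pg)^2\le v^2$ for all $g\in\mathcal G$, and let $\xi=\sup_{g\in\mathcal G}\sum_{i=1}^n(g(X_i)-Pg)$. Then $\xi\le2\E\xi+v\sqrt{2ns}+4Ks/3$ with probability at least $1-e^{-s}$.
\end{fact}

The next fact collects the symmetrization and contraction inequalities; see \cite[Chapter 11]{BLM} and \cite[Chapters 4 and 6]{LT}.

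\begin{fact}
\label{fact:sym}
Let $\mathcal G\subset L_1(P)$ be countable, and let $\chi$ be $1$-Lipschitz with $\chi(0)=0$.
\begin{enumerate}[(i)]
\item $\E\sup_g\sum_i(g(X_i)-Pg)\le2\E\sup_g\sum_i\eps_ig(X_i)$.
\item If all $g\in\mathcal G$ are centered, then $\E\sup_g|\sum_i\eps_ig(X_i)|\le2\E\sup_g|\sum_ig(X_i)|$.
\item For $A\subset\R^n$ we have $\E\sup_{a\in A}\sum_i\eps_i\chi(a_i)\le\E\sup_{a\in A}\sum_i\eps_ia_i$. The same holds with absolute values around both sums and a factor $2$ on the right.
\item Omitting some of the terms does not increase $\E\sup_{a\in A}|\sum_i\eps_ia_i|$.
\end{enumerate}
\end{fact}

We also use that centered Gaussian variables $g_1,\ldots,g_K$ with variances at most $\tau^2$ satisfy
\begin{equation}
\label{eq:gmax}
\E\max_{j\le K}|g_j|\le\tau\sqrt{2\log(2K)},
\end{equation}
and that $\E\max_{j\le K}|g_j|\ge c\sqrt{\log(eK)}$ if they are independent and standard.

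\subsection{Proof of Theorem \ref{th:oracle}.}

Write $\beta=\B(\Delta)>0$ and $\psi=\psi_\Delta$. Let $m_*$ be the least number of the form $2^jm_0$, $j\ge0$, with $m_*\ge8N\beta/\Delta$. Since $8N\beta/\Delta\ge8(s+\Out)\ge m_0$, we have
\begin{equation}
\label{eq:mstar}
m_*\le16N\beta/\Delta\le N/32,
\end{equation}
so $m_*\in\mathcal M$. We work on the intersection of the event of Lemma \ref{lem:uniform} with the events of Lemma \ref{lem:holdout} for all $m\in\mathcal M$. It is determined by the clean sample, and its complement has probability at most
\[
4e^{-s}+2\sum_{j\ge0}e^{-2^js}\le7e^{-s}.
\]

Changing at most $m$ entries of a sequence moves each order statistic by at most $m$ positions. As $m\ge\Out$ for $m\in\mathcal M$, it follows that
\begin{equation}
\label{eq:sandwich}
T_m^{h-1}(\bar f;X')\le T_m^h(f;Y')-Pf\le T_m^{h+1}(\bar f;X'),\qquad|h|\le2,
\end{equation}
and the same is true for the second halves.

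Let $m\le m_*$, $|h|\le3$ and $Z\in\{X',X''\}$, and let $\mathcal I$ be the set of indices retained in $T_m^h(\bar f;Z)$. Then $|\mathcal I|=n-8m\ge N/4$. By Lemma \ref{lem:uniform} and \eqref{eq:mstar},
\[
\Big|\sum_{i\in\mathcal I}\psi(\bar f(Z_i))\Big|\le4N\beta+8m\Delta\le132N\beta.
\]
Since $|u-\psi(u)|=(|u|-\Delta)_+$, we obtain
\begin{equation}
\label{eq:basic}
|T_m^h(\bar f;Z)|\le528\beta+\frac4N\sum_{i\in\mathcal I}\big(|\bar f(Z_i)|-\Delta\big)_+.
\end{equation}
The rest of the argument has three steps.

\textbf{(1)} \emph{The interval at level $m_*$ is short and close to $Pf$.} By Lemma \ref{lem:uniform}, at most $m_*$ of the values $\bar f(Z_i)$ lie outside $[-\Delta,\Delta]$. At level $m_*$, at least $m_*$ values are removed on each side, so the sum in \eqref{eq:basic} vanishes. Together with \eqref{eq:sandwich}, this gives $|T_{m_*}^0(f;Y')-Pf|\le528\beta$ and $R_{m_*}\le1056\beta$. Hence
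\begin{equation}
\label{eq:step1}
|z-Pf|\le1584\beta\quad\text{for all }f\in\F,\ z\in I_{m_*}(f).
\end{equation}

\textbf{(2)} \emph{The intervals at lower levels nearly contain $Pf$.} Let $m<m_*$, and let $H$, $U_m$ and $\F_m$ be as in Lemma \ref{lem:holdout}. If $f\in\F_m$, then fewer than $2m$ indices satisfy $|\bar f(X_i'')|\ge\Delta+H$. For $h=\pm1$ all of them are removed, so the sum in \eqref{eq:basic} with $Z=X''$ is at most $HU_m(f)\le2N\beta$. Therefore
\[
|T_m^{\pm1}(\bar f;X'')|\le536\beta\quad\text{for all }f\in\F_m.
\]
Using this bound, \eqref{eq:sandwich} and Lemma \ref{lem:holdout}, we get
\begin{align*}
R_m&\ge\sup_{f\in\F_m}\left(T_m^1(\bar f;X')-T_m^1(\bar f;X'')\right)\\
&\ge\sup_{f\in\F}T_m^1(\bar f;X')-536\beta\ \ge\ \sup_{f\in\F}\left(T_m^0(f;Y')-Pf\right)-536\beta,
\end{align*}
where infinite values are allowed. In the same way,
\[
R_m\ge\sup_{f\in\F_m}\left(T_m^{-1}(\bar f;X'')-T_m^{-1}(\bar f;X')\right)\ge\sup_{f\in\F}\left(Pf-T_m^0(f;Y')\right)-536\beta.
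\]
Consequently,
\begin{equation}
\label{eq:step2}
\operatorname{dist}(Pf,I_m(f))\le536\beta\quad\text{for all }f\in\F,\ m<m_*.
\end{equation}

\textbf{(3)} \emph{The projections.} The projection of a point $z$ onto a closed interval $I$ lies between $z$ and the projection of $Pf$. Its distance from $Pf$ is therefore at most $\max\{|z-Pf|,\operatorname{dist}(Pf,I)\}$. After the projection onto $I_{m_*}(f)$, the current value is within $1584\beta$ of $Pf$ by \eqref{eq:step1}. By \eqref{eq:step2}, this remains true after each subsequent projection. The theorem follows. \qed

\begin{lemma}
\label{lem:uniform}
With probability at least $1-4e^{-s}$, for both $Z\in\{X',X''\}$ and all $f\in\F$,
\[
\Big|\sum_{i=1}^n\psi(\bar f(Z_i))\Big|\le4N\beta,\qquad\#\{i:\ |\bar f(Z_i)|>\Delta\}\le\frac{8N\beta}{\Delta}.
\]
\end{lemma}
\begin{proof}
Fix one of the halves. Apply Fact \ref{fact:conc} to the class $\{\pm\psi(\bar f)\}$, with $K=2\Delta$ and $v=v(\Delta)$. By Fact \ref{fact:sym}(i) and (iv), the expected supremum is at most $2N\Rad(\Delta)$. Since $P\bar f=0$, we also have $|P\psi(\bar f)|\le P(|\bar f|-\Delta)_+\le b(\Delta)$. Thus, with probability at least $1-e^{-s}$,
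\[
\sup_{f\in\F}\Big|\sum_{i=1}^n\psi(\bar f(Z_i))\Big|\le nb(\Delta)+4N\Rad(\Delta)+v(\Delta)\sqrt{Ns}+\frac83\Delta s\le4N\beta.
\]
Next, let $\chi(u)=(|u|-\Delta/2)_+$ and $g_f=\chi(\psi(\bar f))$. Then $0\le g_f\le\Delta/2$, $Pg_f\le b(\Delta)$ and $Pg_f^2\le v^2(\Delta)$. By Fact \ref{fact:sym}(i), (iii) and (iv), the expected supremum for the class $\{g_f\}$ is again at most $2N\Rad(\Delta)$. Hence $\sup_f\sum_ig_f(Z_i)\le4N\beta$ with probability at least $1-e^{-s}$. It remains to note that $g_f=\Delta/2$ wherever $|\bar f|>\Delta$.
\end{proof}

\begin{lemma}
\label{lem:holdout}
For $m\in\mathcal M$, put $H=N\beta/m$ and
\[
U_m(f)=\sum_{i=1}^n\min\left\{\frac{(|\bar f(X_i'')|-\Delta)_+}{H},1\right\},\qquad\F_m=\{f\in\F:\ U_m(f)<2m\}.
\]
With probability at least $1-2e^{-m}$,
\[
\sup_{f\in\F_m}T_m^1(\bar f;X')=\sup_{f\in\F}T_m^1(\bar f;X'),\qquad
\inf_{f\in\F_m}T_m^{-1}(\bar f;X')=\inf_{f\in\F}T_m^{-1}(\bar f;X').
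\]
\end{lemma}
\begin{proof}
For fixed $f$, the variable $U_m(f)$ is a sum of independent terms in $[0,1]$, and $\E U_m(f)\le nb(\Delta)/H\le m/2$. Hence $\E e^{U_m(f)}\le e^{(e-1)m/2}\le e^m$, and $\Pr(f\notin\F_m)\le e^{-m}$.

Condition on $X'$, and choose $f_1,f_2,\ldots$ such that $T_m^1(\bar f_j;X')$ converges to the supremum over $\F$, finite or not. The set $\F_m$ depends only on $X''$, so each $f_j$ belongs to it with conditional probability at least $1-e^{-m}$. By Fatou's lemma, with at least the same probability $f_j\in\F_m$ for infinitely many $j$. This gives the first equality. The second is proved in the same way.
\end{proof}

\subsection{Proofs of Theorem \ref{th:width} and Corollary \ref{cor:rank}.}

Let $E$ denote the expression in square brackets in \eqref{eq:width}. We may assume that $0<E<\infty$: if $E=0$, all functions in $\F$ are almost surely constant, and the estimator is exact by \eqref{eq:sandwich}. Set
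\[
\kappa=\max(s,\ r/L+\Out),\qquad\Delta=2EN/\kappa.
\]
Let $t=q$ if $\kappa=s$, and $t=p$ otherwise. Then $\nu_t^t\le E^t(N/\kappa)^{t-1}$, and therefore
\[
b(\Delta)\le\nu_t^t(\Delta/2)^{1-t}\le E.
\]
Since $\psi_\Delta^2(u)\le|u|^q\Delta^{2-q}$ and $\Delta\le2EN/s$,
\[
v^2(\Delta)\frac sN\le E^q\Big(\frac Ns\Big)^{q-1}\Big(\frac{2EN}{s}\Big)^{2-q}\frac sN\le2E^2.
\]
Moreover, $\Delta(r/L+s+\Out)/N\le4E$. Lemma \ref{lem:comparison} below now gives $\B(\Delta)\le C_1E=C_1\Delta\kappa/(2N)$. This is at most $\Delta/512$ if the constant $c$ is small enough, and Theorem \ref{th:oracle} yields \eqref{eq:width}.

To prove \eqref{eq:rank-m}, let $V$ be the span of the centered class, and take $p=q=2$ and $L=\lceil C_0r/m\rceil$ with $C_0\ge1$ a large constant. Then $r/L\le m/C_0\le N/C_0$, so Theorem \ref{th:width} applies, and $\varphi(L)\le2C_0\varphi(r/m)$.

For \eqref{eq:rank}, let $x=r\sigma^2/w^2$, which is at least $1$ by \eqref{eq:CS}. Put
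\[
\Lambda=\log(ex),\qquad m_\star=r/\sqrt{x\Lambda}.
\]
Then $m_\star\le\sqrt r\,w/\sigma\le\min(r,N)$. Since $\Lambda/2\le\log(e\sqrt{x\Lambda})\le\Lambda$, we have
\begin{equation}
\label{eq:balance}
\sigma\sqrt{m_\star}=\sqrt{w\sigma}\,(r/\Lambda)^{1/4}\le w\sqrt{\varphi(r/m_\star)}\le\sqrt{2w\sigma}\,(r/\Lambda)^{1/4}.
\end{equation}
Hence \eqref{eq:rank} is \eqref{eq:rank-m} with $m=m_\star$. \qed

\begin{lemma}
\label{lem:comparison}
If $\dim V\le r$, then for every $\Delta>0$ and every integer $L\ge1$,
\[
\Rad(\Delta)\le4\Emp(\F_V^\perp)+Cw(\F_V)\sqrt{\frac{\varphi(L)}{N}}+\frac{\Delta r}{NL}.
\]
\end{lemma}
\begin{proof}
For $V=\{0\}$ this follows from Fact \ref{fact:sym}(ii) and (iii). Otherwise we may assume that $\dim V=r$. Let $\zeta:S\to\R^r$ be the vector formed by an orthonormal basis of $V$, and write
\[
\bar f=\langle u_f,\zeta\rangle+h_f,\qquad u_f\in\R^r,\quad h_f\in\F_V^\perp.
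\]
Put $\|z\|_\F=\sup_f|\langle u_f,z\rangle|$. Then $w(\F_V)=\E\|g\|_\F$ for a standard Gaussian vector $g\in\R^r$.

We realize the sample as a part of a sample $L$ times larger. Let $X_{il}$, $i\le N$, $l\le L$, be independent with law $P$, and set $Z_{il}=\zeta(X_{il})$. Lemma \ref{lem:barrier} provides a set $J$ of index pairs, determined by this array, such that
\begin{equation}
\label{eq:J}
\E|J|\le r,\qquad\sum_{(i,l)\notin J}Z_{il}Z_{il}^T\preceq4NL\,I_r.
\end{equation}
Let $g_{il}$ be independent standard Gaussian variables, independent of the array. Let $l(i)$ be the index maximizing $|g_{il}|$ in row $i$, and define
\[
X_i=X_{i\,l(i)},\qquad\eps_i=\operatorname{sign}g_{i\,l(i)},\qquad K=\{i:\ (i,l(i))\in J\}.
\]
The indices $l(i)$ are independent, uniform and independent of the array. So the $X_i$ are i.i.d.\ with law $P$, and $\E|K|=\E|J|/L\le r/L$. The $\eps_i$ are independent signs, independent of the array and of the indices $l(i)$.

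Bound the terms with $i\in K$ by $\Delta$, and apply Fact \ref{fact:sym}(iii) to the others, conditionally on the array and the indices. This gives
\begin{equation}
\label{eq:split}
N\Rad(\Delta)\le\frac{\Delta r}{L}+2\,\E\sup_{f\in\F}\Big|\sum_{i\notin K}\eps_ih_f(X_i)\Big|+2\,\E\Big\|\sum_{i\notin K}\eps_i\zeta(X_i)\Big\|_\F.
\end{equation}
By Fact \ref{fact:sym}(iv) and (ii), the second term is at most $4N\Emp(\F_V^\perp)$.

For the last term, let $a_L=\E\max_{l\le L}|g_{1l}|\ge c\sqrt{\log(eL)}$. Given the array, all the indices $l(i)$ and all the signs $\eps_i$, the conditional expectation of $g_{il}$ equals $a_L\eps_i$ if $l=l(i)$, and $0$ otherwise. Hence, by Jensen's inequality,
\[
a_L\,\E\Big\|\sum_{i\notin K}\eps_i\zeta(X_i)\Big\|_\F\le\E\Big\|\sum_{(i,l)\notin J}g_{il}Z_{il}\Big\|_\F.
\]
Given the array, the vector on the right is centered Gaussian with covariance at most $4NL\,I_r$, by \eqref{eq:J}. Adding an independent centered Gaussian vector makes the covariance equal to $4NL\,I_r$ and cannot decrease the expected seminorm. So the right side is at most $2\sqrt{NL}\,w(\F_V)$. Substitution into \eqref{eq:split} completes the proof.
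\end{proof}

\subsection{Proof of Theorem \ref{th:minimax}.}

The upper bound follows from \eqref{eq:rank-m}, and from \eqref{eq:width} with $V=\{0\}$ combined with \eqref{eq:CS}.

For the lower bound, set
\[
\alpha(m)=\sigma\sqrt m,\qquad\gamma(m)=w\sqrt{\varphi(r/m)},\qquad\bar m=\min(r,N).
\]
We apply Lemma \ref{lem:code} below to Reed--Solomon codes. Let $Q\ge\max(r,5)$ be a prime and $1\le\ell\le r/2$ an integer. Evaluate the polynomials of degree at most $\ell$ over the field with $Q$ elements at $r$ distinct points. This produces $Q^{\ell+1}$ words of length $M=r$, any two of which agree in at most $D=\ell$ positions. We multiply the functions of the lemma by a number $a>0$. Since $7e^{-s}<1/2$, the lemma shows that $\M\ge a\eta/4$ whenever the resulting class satisfies $w(\F)\le w$ and $\sigma(\F)\le\sigma$.

\textbf{(1)} Let $1\le m\le\bar m$. Take $\ell=\max(1,\lfloor m/2\rfloor)$, so that $m/4\le\ell\le\min(m,r/2)$. Let $\eta=\ell/(4N)$ and
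\[
a\sqrt\eta=\min\left\{\sigma,\ \frac w2,\ \frac w4\sqrt{\frac{\varphi(r/\ell)}{\ell}}\right\}.
\]
The constraints hold by Lemma \ref{lem:code}(i). As $a\eta/4=a\sqrt\eta\sqrt{\ell/N}/8$ and $\sigma\le w$, we obtain
\begin{equation}
\label{eq:low1}
\sqrt N\,\M\ge c\min\{\alpha(m),\gamma(m)\}.
\end{equation}

\textbf{(2)} If $N\le r$, then
\begin{equation}
\label{eq:low2}
\sqrt N\,\M\ge c\min\{\sigma\sqrt r,\gamma(N)\}.
\end{equation}
For $r<8N$ this follows from \eqref{eq:low1} with $m=N$. For $r\ge8N$, take $\ell=4N$ and $\eta=1$. Lemma \ref{lem:code}(i) gives $\sigma(\F)\le2a\sqrt{N/r}$ and $w(\F)\le8a\sqrt{N/\varphi(r/N)}$. So we may take $a\sqrt N=\min\{\sigma\sqrt r/2,\ \gamma(N)/8\}$.

\textbf{(3)} We claim that $\sqrt N\,\M\ge c\Psi$. The functions $\alpha,\gamma$ are continuous and $\alpha(1)\le\gamma(1)$. If $\alpha(\bar m)\ge\gamma(\bar m)$, then $\alpha(m)=\gamma(m)$ for some $m\in[1,\bar m]$, and \eqref{eq:low1} proves the claim. Suppose that $\alpha(\bar m)<\gamma(\bar m)$. If $\bar m=r$, then \eqref{eq:low1} gives $\sqrt N\,\M\ge c\sigma\sqrt r\ge c\Psi$. If $\bar m=N$, then $\Psi\le\min\{\sigma\sqrt r,2\gamma(N)\}$, and \eqref{eq:low2} applies.

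\textbf{(4)} The remaining term comes from the usual two-point argument \cite{DLLO,Minsker}. Let $\eta=\max(s,\Out)/(8N)$, let $P_\pm=(1-\eta)\delta_0+\eta\delta_{\pm1}$, and let $\F$ consist of the single function $f(x)=\sigma x/\sqrt\eta$. The constraints hold, and $P_\pm f=\pm\sigma\sqrt\eta$. The adversary replaces the nonzero observations by zeros whenever there are at most $\Out$ of them. The observed sample then consists of zeros with probability at least $(1-\eta)^N\ge e^{-s/4}$ if $s\ge\Out$, and at least $7/8\ge e^{-s/4}$ if $s<\Out$. Under one of the two laws, any estimator therefore errs by at least $\sigma\sqrt\eta$ with probability at least $e^{-s/4}/2>7e^{-s}$. Hence $\M\ge\sigma\sqrt\eta$, which completes the proof of the lower bound.

Finally, assume that $w\le\sigma\sqrt r$ and $N\ge\sqrt r\,w/\sigma$. Then $1\le x\le r$ for $x=r\sigma^2/w^2$, so the number $m_\star$ from \eqref{eq:balance} lies in $[1,\bar m]$. As $\alpha$ increases and $\gamma$ does not, $\alpha(m)+\gamma(m)\ge\min\{\alpha(m_\star),\gamma(m_\star)\}$ for all $m$. Since also $\alpha(m_\star)\le\sigma\sqrt r$, the formula for $\Psi$ follows from \eqref{eq:balance}. \qed

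\begin{lemma}
\label{lem:code}
Let $Q\ge4$ and $\ell\ge1$. Let $\mathcal C\subset\{1,\ldots,Q\}^M$ contain at least $Q^{\ell+1}$ words, any two of which agree in at most $D$ positions, where $1\le D\le M/2$. On $S=\{0\}\cup(\{1,\ldots,M\}\times\{1,\ldots,Q\})$, define for $\omega\in\mathcal C$
\[
\Gamma_\omega=\{(t,\omega_t):\ t\le M\},\qquad f_\omega=\mathbf 1_{\Gamma_\omega},\qquad
P_\omega=(1-\eta)\delta_0+\frac\eta M\sum_{z\in\Gamma_\omega}\delta_z,
\]
where $0<\eta\le\min\{1,\ell/(4N)\}$. Let $\F=\{f_\omega:\omega\in\mathcal C\}$.
\begin{enumerate}[(i)]
\item Under each $P_\omega$ we have $r(\F)\le M$, $\Emp(\F)\le2\eta$ and
\[
\sigma^2(\F)\le\eta\max\Big\{1-\eta,\frac DM\Big\},\qquad
w(\F)\le\sqrt{\eta(1-\eta)}+2\sqrt{\frac{\eta D}{\varphi(M/D)}}.
\]
\item For any, possibly randomized, estimator $\widetilde\theta$ based on $N$ uncorrupted observations, there is $\omega\in\mathcal C$ such that under $P_\omega$
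\[
\Pr\Big(\sup_{f\in\F}|\widetilde\theta(f)-P_\omega f|\ge\eta/4\Big)\ge1/2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The measure $P_\omega$ has at most $M+1$ atoms, so the centered functions form a space of dimension at most $M$. If $K$ is the number of nonzero observations, then $|P_Nf-P_\omega f|\le K/N+\eta$ for all $f\in\F$, whence $\Emp(\F)\le2\eta$. The function $f_\omega$ has variance $\eta(1-\eta)$. Every other function in $\F$ coincides almost surely with the indicator of a subset of $\Gamma_\omega$ with at most $D$ points. There are at most $(eM/D)^D$ such subsets, and each indicator has variance at most $\eta D/M$. By \eqref{eq:gmax}, their contribution to the width is at most $2\sqrt{\eta D/M}\sqrt{D\log(eM/D)}$, as claimed.

(ii) Draw $\omega$ uniformly from $\mathcal C$. The set of nonzero observations and their first coordinates are independent of $\omega$. Condition on them and on the internal randomness of the estimator. The sample then takes at most $Q^K$ values as $\omega$ varies. If $K\le\ell$, any rule for guessing $\omega$ is thus correct with conditional probability at most $Q^\ell/|\mathcal C|\le1/4$. By Markov's inequality, $\Pr(K>\ell)\le N\eta/\ell\le1/4$. So no rule is correct with probability greater than $1/2$.

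On the other hand, $P_\omega f_\omega=\eta$, while $P_\omega f_{\omega'}\le\eta/2$ for $\omega'\ne\omega$. If the uniform error is less than $\eta/4$, then $\omega$ is the only word with $\widetilde\theta(f_\omega)>3\eta/4$, and it can be guessed correctly. Averaged over $\omega$, this event therefore has probability at most $1/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:oracle}.}

Use Lemma \ref{lem:code} with $\eta=1$ and the Reed--Solomon code with $\ell=D=4N$ and $M=Q$, where $Q\ge8N$ is a large prime. Append to each observation independent random signs $\xi$ and $(\xi_\omega)_{\omega\in\mathcal C}$. Set $\tau=(\ell/Q)^{1/4}$ and
\[
\phi_\omega=\xi f_\omega+\tau\xi_\omega,\qquad\F=\{\pm\phi_\omega:\ \omega\in\mathcal C\}.
\]
These functions are centered and bounded by $2$.

Let $\omega$ be the true word. For $\omega'\ne\omega$ we have $\|f_{\omega'}\|_{L_4}\le\tau$ and $\|\phi_{\omega'}\|_{L_2}\le\sqrt2\tau$, while $\|\phi_\omega\|_{L_2}\le\sqrt2$. By \eqref{eq:gmax},
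\[
w(\F)\le\sqrt2+2\tau\sqrt{\log(2Q^{\ell+1})},
\]
which is at most $2$ if $Q$ is large enough.

For distinct $f,h\in\F\cup\{0\}$, write $f-h=\xi A+\tau A'$, where $A$ collects the indicators and $A'$ the signs $\xi_{\omega'}$. The two terms are orthogonal, $|A'|\le2$ and $\|A'\|_{L_2}\ge1$. If neither $f$ nor $h$ equals $\pm\phi_\omega$, then $\|f-h\|_{L_4}\le4\tau\le4\|f-h\|_{L_2}$. Otherwise $|A|\ge1$ with probability at least $1/2$, so $\|f-h\|_{L_2}\ge1/\sqrt2$, while $\|f-h\|_{L_4}\le4$. This proves the norm equivalence.

Finally, the expectation of $\phi_{\omega'}^2$ equals $P_\omega f_{\omega'}+\tau^2$ for every $\omega'\in\mathcal C$, and the appended signs are independent of $\omega$. An estimator of the second moments is thus a randomized estimator in the setting of Lemma \ref{lem:code}(ii), and the claim follows. \qed

\subsection{Proof of Proposition \ref{prop:ambient}.}
\label{sec:proof-ambient}

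We first transfer Lemma \ref{lem:code} to $\R^d$ for $d\ge MQ$. Label $MQ$ of the coordinates by the pairs $(t,y)$. Map $0\in S$ to the origin and $(t,y)$ to the corresponding basis vector, and define
\[
\|x\|=\max\left\{\|x\|_\infty,\ \max_{\omega\in\mathcal C}\Big|\sum_{t=1}^Mx_{(t,\omega_t)}\Big|\right\}.
\]
The sums are the functions $f_\omega$. Under $P_\omega$, each coordinate functional is almost surely the indicator of at most one point of $\Gamma_\omega$, and such indicators were already counted in the proof of part (i). Hence the bounds of part (i) hold for $\operatorname{rank}\Sigma$, for $\E\|G\|$ and for the largest variance over the dual ball. By part (ii), any estimator satisfies $\|\widetilde\mu-\mu\|\ge\eta/4$ with probability at least $1/2$ under some $P_\omega$. In the proof of Theorem \ref{th:minimax} one can choose $Q\le3r$ by Bertrand's postulate, which justifies the remark after Corollary \ref{cor:vector}.

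To save on the dimension we use a smaller alphabet. Let $D=\lfloor d^{1/3}/3\rfloor$, $M=D^2$ and $Q=6D$, so that $MQ\le d$. At most $\binom MDQ^{M-D}$ words agree with a given word in $D$ or more positions. The greedy construction of Gilbert and Varshamov therefore yields a code with pairwise agreements less than $D$ and
\[
|\mathcal C|\ge Q^D\Big/\binom MD\ge\Big(\frac{QD}{eM}\Big)^D\ge2^D.
\]
So Lemma \ref{lem:code} applies with $\ell=\lfloor D/\log_2Q\rfloor-1\ge cd^{1/3}/\log d$, provided $d$ is large enough. For $N\ge d^{1/3}$, take $\eta=\ell/(4N)\le1$. Then $\E\|G\|\le\sqrt\eta\,(1+2\sqrt{\log(eD)})$, and
\[
\frac\eta4=\frac{\sqrt\eta}{8}\sqrt{\frac\ell N}\ge c\,\frac{d^{1/6}}{\log d}\,\frac{\E\|G\|}{\sqrt N}.\tag*{\qed}
\]

\section{Supplementary results.}
\label{sec:supp}

The proof of the following lemma adapts the barrier argument of \cite{BSS,SV}.

\begin{lemma}
\label{lem:barrier}
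Let $Z_1,\ldots,Z_k$ be i.i.d.\ vectors in $\R^r$ with $\E Z_1Z_1^T=I_r$. There is a set $J\subset\{1,\ldots,k\}$, depending measurably on these vectors, such that
\[
\E|J|\le r,\qquad\sum_{i\notin J}Z_iZ_i^T\preceq4kI_r.
\]
\end{lemma}
\begin{proof}
Set $B_0=2kI_r$. Given a positive definite $B_{i-1}$, let $A_i=B_{i-1}+2I_r$. If $Z_i^TA_i^{-1}Z_i>1/2$, put $i$ in $J$ and set $B_i=A_i$. Otherwise set $B_i=A_i-Z_iZ_i^T$. In both cases $B_i\succeq A_i/2\succ0$. In particular, $B_k=4kI_r-\sum_{i\notin J}Z_iZ_i^T$ is positive definite.

By the Sherman--Morrison formula, in both cases
\[
\tr B_i^{-1}\le\tr A_i^{-1}+2Z_i^TA_i^{-2}Z_i.
\]
The matrix $A_i$ is independent of $Z_i$, and $(\lambda+2)^{-1}+2(\lambda+2)^{-2}\le\lambda^{-1}$ for $\lambda>0$. Hence
\[
\E\tr B_i^{-1}\le\E\left(\tr A_i^{-1}+2\tr A_i^{-2}\right)\le\E\tr B_{i-1}^{-1}\le\ldots\le\frac{r}{2k}.
\]
Markov's inequality now gives $\Pr(i\in J)\le2\E\tr A_i^{-1}\le2\E\tr B_{i-1}^{-1}\le r/k$.
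\end{proof}

The last lemma justifies the comparison made in section \ref{sec:comparison}.

\begin{lemma}
\label{lem:fixed}
Let $1\le k\le\min(N/8,r/32)$ be an integer. There exist a class $\F$ and a distribution $P$ with $r(\F)\le r$ and $w(\F)>0$ such that
\[
\Emp(\F)\ge cw(\F)\sqrt{\varphi(r/k)/N}.
\]
With probability at least $3/4$, the same lower bound holds for the uniform error of the trimmed mean that removes $k$ values on each side.
\end{lemma}
\begin{proof}
Let $\eta=8k/N$. Let $P$ give mass $1-\eta$ to $0$ and mass $\eta/r$ to each of $1,\ldots,r$, and let $\F$ consist of the indicators of subsets of $\{1,\ldots,r\}$ with at most $2k$ elements. As in Lemma \ref{lem:code}(i),
\[
w(\F)\le2\sqrt{\frac{2k\eta}{\varphi(r/(2k))}}\le\frac{12k}{\sqrt{N\varphi(r/k)}}.
\]
By Chebyshev's inequality, with probability at least $3/4$ there are at least $2k$ nonzero observations. In that case some $f\in\F$ equals $1$ on at least $2k$ observations, so both its empirical mean and its trimmed mean are at least $k/N$. On the other hand, $Pf\le2k\eta/r\le k/(2N)$. Both errors are thus at least $k/(2N)$, and the claims follow.
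\end{proof}

\end{document}
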